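\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Sampling the realizations of any degree sequence\\ in nearly linear time per sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The switch Markov chain is now known to mix in polynomial time on every graphic degree sequence, P-stable or not. It is not fast on all of them: for a sequence with $m$ edges it may need order $m^2$ steps to forget its current state. Samplers with nearly linear running time are known only under restrictions on the degrees.

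We show that for every graphic degree sequence, after a polynomial time preprocessing, realizations can be generated in time $m\log^{O(1)}n$ each. Every output is exactly uniform, and the values of any statistic with polynomially many possible values are independent up to a polynomially small error. The proof rests on a weighted Poincaré inequality which is valid for all degree sequences. The same method gives a bounded differences inequality for uniform realizations, and a simple switch chain with relaxation time at most $n(n-1)$.
\end{abstract}

\section{Introduction}

This paper is about the cost of one random realization of a degree sequence when many realizations are needed, as in the statistical tests which motivate the sampling problem.

First we fix the notation. Let $D=(d_1,\dots,d_n)$ be a graphic sequence with $n\ge4$ and $d_1\ge\dots\ge d_n\ge1$, and put $m=\frac12\sum d_i$. The set of its \textbf{realizations}, that is, of the simple graphs on $\{1,\dots,n\}$ with these degrees, is $\G(D)$. Probabilities, expectations and inner products refer to the uniform distribution on $\G(D)$. The open and closed neighbourhoods of $x$ are $N(x)$ and $N[x]$. A \textbf{switch} replaces two disjoint edges $vj,ul$ by two non-edges $uj,vl$. It is classical that switches connect $\G(D)$. The \textbf{relaxation time} of a reversible chain is the inverse of its spectral gap. The symbols $\lesssim$, $\gtrsim$, $\asymp$ and $O(\cdot)$ hide absolute constants only.

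Kannan, Tetali and Vempala \cite{KTV} initiated the study of the mixing time of the chain which tries a random switch in each step. The known results fall into three groups.
\begin{enumerate}[(S1)]
\item The chain is rapidly mixing on the P-stable families of Jerrum and Sinclair \cite{JS}, see \cite{unified}. Erdős, Miklós and Soukup \cite{EMS} proved that the fully graphic regions defined by the length and the extreme degrees are P-stable. This was extended in \cite{ELNS} to regions with a prescribed degree sum.
\item Fu, Qin and Wang \cite{FQW} proved rapid mixing for all bipartite degree sequences, and OpenAI \cite{OAI} for all graphic sequences, with mixing time at most $2n^8$. The latter paper also gives an exactly uniform sampler with expected polynomial running time. Both proofs show that the Curveball chain \cite{CBS}, which redistributes the neighbours of two random vertices, has relaxation time at most $\binom n2$. That many Curveball steps take time $O(nm)$.
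\item Much better bounds hold for special sequences. Arman, Gao and Wormald \cite{AGW} sample in expected time $O(m)$ if $d_1^4=O(m)$. For the switch chain see Tikhomirov and Youssef \cite{TY} on sparse regular bipartite graphs, and Robertson \cite{Rob} on the range $m\gtrsim d_1^8$.
\end{enumerate}
The gap between (S2) and (S3) cannot be closed by a better analysis of the usual switch chain. Add any number of universal vertices to two disjoint edges. The resulting sequence has three realizations, and a random pair of edges can be switched with probability $O(m^{-2})$. So we ask: \emph{does every degree sequence admit samples at nearly linear cost?} Our main result (Theorem \ref{tm:main}) answers this for the cost per sample.

\begin{theorem*}
There is a randomized algorithm which, given a graphic sequence $D$ and $0<\varepsilon<1/2$, performs a preprocessing in expected time polynomial in $n$ and $\log(1/\varepsilon)$, and then outputs realizations $G_1,G_2,\dots$ in expected time $O(m\log^{10}(n/\varepsilon))$ each. Moreover,
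\begin{enumerate}[\rm(1)]
\item every $G_i$ is exactly uniform on $\G(D)$;
\item if a function $f$ on $\G(D)$ takes at most $R$ values, then for every $k$ the distribution of $(f(G_1),\dots,f(G_k))$ is within total variation distance $kR\varepsilon$ of the distribution obtained from $k$ independent uniform realizations.
\end{enumerate}
\end{theorem*}

Writing down a realization takes time $m$, so the bound is optimal up to the logarithmic factor. The theorem has two limitations. The preprocessing is polynomial and not nearly linear, and (2) concerns the values of a statistic, not the joint distribution of the whole graphs. We return to both in Section \ref{sec:conj}.

The proofs in (S2) square the Curveball generator, following Caputo \cite{Cap}, and show that the cross terms are non-negative. We find out how large these terms are. Section \ref{sec:pairs} explains how a lower bound for them turns into a weighted Poincaré inequality, and Section \ref{sec:three} proves such a bound for the terms belonging to three vertices. In Section \ref{sec:typical} we estimate the weights on a typical realization. Here we compare $D$ with its perturbations, as in the theory of P-stability, but no stability assumption is needed. Section \ref{sec:alg} constructs a chain whose rates dominate the weights and which can be simulated quickly.

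We obtain two further statements along the way (Theorems \ref{tm:pair} and \ref{tm:ES}).

\begin{theorem*}
Choose two vertices uniformly, and apply a uniformly chosen switch which exchanges two neighbours between them, if there is one. For every $D$ this chain has relaxation time at most $n(n-1)$.
\end{theorem*}

\begin{theorem*}
If $|f(G)-f(G')|\le\sum_{xy\in G\triangle G'}c_{xy}$ for all $G,G'\in\G(D)$, where $c_{xy}\ge0$, then $\Var f\lesssim\log^3n\sum_{xy}c_{xy}^2$.
\end{theorem*}

For independent edges the last inequality holds without the logarithm, by the Efron--Stein inequality. For prescribed degrees the classical tool is Wormald's inequality for the configuration model \cite[Theorem 2.19]{Wor}, which transfers to simple graphs only when a random configuration is simple with sufficient probability.

\section{Redistributing the neighbours of two vertices}\label{sec:pairs}

In this section we introduce the operators used throughout the paper.

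Let $e=uv$ be a pair of vertices with $u<v$, so $d_u\ge d_v$. Let $S_e$ be the set of vertices outside $e$ which are adjacent to exactly one of $u$ and $v$. Those adjacent to $v$ are the \textbf{tokens} of $e$. Write $t_e$ for their number and $s_e=|S_e|=d_u-d_v+2t_e$. The \textbf{$e$-fibre} of $G$ consists of the realizations obtained by making any $t_e$-subset of $S_e$ the set of tokens and changing nothing else. Moving one token is an \textbf{$e$-switch}. Let $|\nabla_ef|^2(G)$ be the sum of $(f(G')-f(G))^2$ over the $t_e(s_e-t_e)$ graphs $G'$ obtained by an $e$-switch.

We recall some standard facts about functions on the $t$-subsets $X$ of an $s$-set, see \cite{Fil}. They split into orthogonal \emph{levels} $k=0,\dots,\min(t,s-t)$, which are pairwise inequivalent irreducible representations of the symmetric group. Level $k$ has dimension $\binom sk-\binom s{k-1}$, and it is spanned by the products
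\begin{equation}\label{eq:chi}
\chi(X)=\prod_{i=1}^k\big(\one_{p_i\in X}-\one_{p_i'\in X}\big)
\end{equation}
formed with $2k$ distinct points. If $\tau_{xy}$ is the transposition of $x$ and $y$, then $\sum_{x<y}(\id-\tau_{xy})$ has eigenvalue $k(s-k+1)$ on level $k$. Hence, inside an $e$-fibre with $t_e\ge1$,
\begin{equation}\label{eq:slice}
\Var f\le\E|\nabla_ef|^2/(2s_e).
\end{equation}

Let $P_e$ be the averaging over $e$-fibres, $h_e=\id-P_e$ and $H=\sum_eh_e$. Since switches connect $\G(D)$, the kernel of $H$ consists of the constants. The next lemma is the duality argument familiar from the $L^2$ proof of the Brascamp--Lieb variance inequality \cite{BL}.

\begin{lemma}\label{lm:dual}
Let $\Gamma_e$ be positive functions on $\G(D)$ such that $\sum_e\E[\Gamma_e(h_eg)^2]\le K\|Hg\|^2$ for all $g$. If each function $z_e$ is constant on the $e$-fibres, then for every $f$
\[
\Var f\le K\sum_e\E\big[(f-z_e)^2/\Gamma_e\big].
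\]
\end{lemma}
\begin{proof}
Choose $g$ with $Hg=f-\E f$. Then $\Var f=\sum_e\E[(f-z_e)h_eg]$. Apply the Cauchy--Schwarz inequality and use $\|Hg\|^2=\Var f$.
\end{proof}

For a triple $\Delta$ of vertices put $H_\Delta=\sum_{e\subset\Delta}h_e$. The operators $h_e$ are orthogonal projections, so
\begin{equation}\label{eq:square}
\|Hg\|^2=\sum_e\|h_eg\|^2+\sum_\Delta\langle g,(H_\Delta^2-H_\Delta)g\rangle+\sum_{e}\sum_{e'\cap e=\emptyset}\langle h_eg,h_{e'}g\rangle .
\end{equation}
The last two sums are non-negative by \cite{FQW,OAI}. We strengthen the first fact in Section \ref{sec:three}. The second is strengthened by the following proposition, proved in the Appendix.

\begin{proposition}\label{pr:disjoint}
The last sum in \eqref{eq:square} is at least $\frac12\sum_e\E[t_e(h_eg)^2]$.
\end{proposition}

\begin{theorem}\label{tm:pair}
The chain which chooses a uniform pair $e$, and applies a uniform $e$-switch if there is one, has relaxation time at most $n(n-1)$.
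\end{theorem}
\begin{proof}
The number of $e$-switches is constant on each $e$-fibre, so the chain is symmetric. Apply Lemma \ref{lm:dual} with $K=1$, $\Gamma_e=1+t_e/2$ and $z_e=P_ef$. By \eqref{eq:slice},
\[
\Var f\le\sum_e\E\Big[\frac{|\nabla_ef|^2}{t_e(s_e-t_e)};\ t_e\ge1\Big].
\]
The right-hand side is $n(n-1)$ times the Dirichlet form of the chain.
\end{proof}

\section{The contribution of a third vertex}\label{sec:three}

In this section we bound the middle sum of \eqref{eq:square} from below.

Fix $\Delta=\{u,v,w\}$. A \emph{cell} is obtained by fixing the edges which avoid $\Delta$ and, for each outside vertex, the number of its neighbours in $\Delta$. This also fixes the number of edges inside $\Delta$. Until Corollary \ref{cor:weighted} we work in one cell, with its uniform distribution.

We encode the cell as in \cite{FQW,OAI}. Let $I$ and $J$ be the sets of outside vertices with one and with two neighbours in $\Delta$, respectively. Colour an element of $I$ by its neighbour in $\Delta$, and an element of $J$ by its non-neighbour. If $\Delta$ spans two edges, add an extra element to $I$, coloured by their common vertex. If $\Delta$ spans one edge, add an extra element to $J$, coloured by the vertex outside that edge. Let $a_x$ and $b_x$ be the numbers of elements of colour $x$ in $I$ and in $J$. We call these six numbers the \emph{counts}.

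The cell is in bijection with the set of all colourings satisfying $a_x-b_x=\delta_x$ for $x\in\Delta$, where $\delta_x-d_x$ is a constant independent of $x$. For $\{x,y,z\}=\Delta$, a $yz$-fibre is obtained by fixing the colour class of $x$. The other elements correspond to $S_{yz}$, the extra element standing for the vertex $x$. Exactly $a_y+b_z$ of them are adjacent to $y$, so
\begin{equation}\label{eq:t}
t_{yz}=a_z+b_y\qquad\text{if }d_y\ge d_z .
\end{equation}
Write $E_x=P_{yz}$, $h_x=\id-E_x$ and
\[
B(g)=\sum_{x\in\Delta}\|h_xg\|^2-\Var g .
\]

Let $u<v$, $t=t_{uv}$ and $s=s_{uv}$. Call $w$ \textbf{exceptional} if $a_u=a_v=b_u=b_v=1$ and $a_w=b_w=0$. Reading fractions with denominator $0$ as $\infty$, define
\[
\gamma_{uv,w}=\begin{cases}
\min\big\{\frac ts,\frac{a_w+1}{a_u+a_v},\frac{b_w+1}{b_u+b_v}\big\}&\text{if $t\ge2$, $d_u\ge d_w\ge d_v$, $w$ is not exceptional},\\[3pt]
\min\big\{1,\frac{a_u+1}{a_w+b_w+1},\frac{a_w}{a_u}\big\}&\text{if $a_v=1$ and $b_u=0$},\\[3pt]
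\min\big\{1,\frac{b_v+1}{a_w+b_w+1},\frac{b_w}{b_v}\big\}&\text{if $b_u=1$ and $a_v=0$},\\[3pt]
0&\text{otherwise.}
\end{cases}
\]

\begin{theorem}\label{tm:three}
Every function $g$ on the cell satisfies $\E[\gamma_{uv,w}(h_wg)^2]\lesssim B(g)$. In particular, $B(g)\ge0$.
\end{theorem}

The inequality $B\ge0$ is the three-row inequality of \cite{FQW}. As in that paper, we treat the counts separately from the positions of the colours. Let $A_I$ and $A_J$ be the averagings over all permutations of $I$ and of $J$. They commute with each other, with every $E_x$, and with multiplication by functions of the counts. So it is enough to prove the theorem on each of their four joint eigenspaces. We need three lemmas first.

\subsection{Functions of the positions}

\begin{lemma}\label{lm:multi}
Colour a non-empty set $I$ uniformly with three colour classes of given sizes $a_x$, and put $\alpha_x=a_x/|I|$. Then $\Var g\le\sum_x(1-\alpha_x)\,\E\Var(g\mid\text{class of }x)$.
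\end{lemma}
\begin{proof}
We may assume that $\E g=0$ and that every $\alpha_x<1$. Let $\bar g_x$ be the conditional expectation of $g$ given the class of $x$. Since $\sum(1-\alpha_x)=2$, the claim says that $\sum(1-\alpha_x)\|\bar g_x\|^2\le\|g\|^2$. Put $g_x=(1-\alpha_x)\bar g_x$ and $\beta_x=\alpha_x/(1-\alpha_x)$. By the Cauchy--Schwarz inequality for $\langle g,\sum g_x\rangle$, it suffices to show $\|\sum g_x\|^2\le\sum(1+\beta_x)\|g_x\|^2$, that is,
\begin{equation}\label{eq:gram}
\sum_{x\ne y}\langle g_x,g_y\rangle\le\sum_x\beta_x\|g_x\|^2 .
\end{equation}
If $X,Y$ are the classes of $x,y$ and $\chi$ is as in \eqref{eq:chi}, then $\E[\chi(X)\mid Y]$ vanishes where $\chi(Y)=0$, and elsewhere it equals $(-1)^k\chi(Y)\prod_{i<k}\frac{a_x-i}{|I|-a_y-i}$. So \eqref{eq:gram} can be checked level by level, and on level $k$ the correlation of $g_x$ and $g_y$ is at most $(\beta_x\beta_y)^{k/2}$. Note that $\beta_x\beta_y\le1$.

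For $k\ge2$, inequality \eqref{eq:gram} follows from $(\sum\beta_x\|g_x\|)^2\le\sum\beta_x(1+\beta_x)\|g_x\|^2$, which holds because $\sum\beta_x/(1+\beta_x)=1$. For $k=1$, the function $g_x$ is the sum over the class of $x$ of a vector $\xi_x\in\mathbb R^I$ with coordinate sum $0$. With $c=|I|/(|I|-1)$ we have $\|g_x\|^2=c\alpha_x(1-\alpha_x)|\xi_x|^2$ and $\langle g_x,g_y\rangle=-c\alpha_x\alpha_y\,\xi_x\cdot\xi_y$. Thus the right side of \eqref{eq:gram} exceeds the left by $c|\sum\alpha_x\xi_x|^2$.
\end{proof}

We return to the cell. Let $E_x^I$ be the conditional expectation given the class of $x$ and the colouring of $J$, and define $E_x^J$ symmetrically.

\begin{lemma}\label{lm:pos}
Suppose that $A_Ig=0$ and $I\neq\emptyset$, and put $\alpha_x=a_x/|I|$. Then each of
\[
\sum_x\E[\alpha_x(h_xg)^2],\qquad\E[g^2\min_x\alpha_x],\qquad\|E^I_wg-E_wg\|^2
\]
is at most $B(g)$. The same holds with $J$ in place of $I$.
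\end{lemma}
\begin{proof}
Given the colouring of $J$, the counts are fixed and $g$ has mean $0$. So Lemma \ref{lm:multi} applies conditionally, and gives
\[
B(g)\ge\sum_x\E\big[\alpha_x(g-E_x^Ig)^2+(E_x^Ig-E_xg)^2\big].
\]
The third bound is immediate. The first follows by orthogonality, as $\alpha_x\le1$ is determined by the class of $x$. For the second, apply Lemma \ref{lm:multi} conditionally once more.
\end{proof}

\subsection{Functions of the counts}

Put $X_x=\min(a_x,b_x)$ and $\kappa_x=|\delta_x|$. The sum $\ell=\sum_xX_x$ is constant on the cell, and every non-negative integer vector $X$ with this sum has probability proportional to
\begin{equation}\label{eq:law}
\prod_x\frac1{a_x!\,b_x!}=\prod_x\frac1{X_x!\,(X_x+\kappa_x)!}.
\end{equation}
If $\ell=0$, then the counts are constant.

\begin{lemma}\label{lm:count}
If $\ell\ge1$ and $g$ depends only on the counts, then
\[
B(g)\gtrsim\min\Big\{1,\frac{\ell+\min(\kappa_u,\kappa_v)}{\ell+\kappa_w}\Big\}\|h_wg\|^2 .
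\]
\end{lemma}
\begin{proof}
Put $c_x(k)=k(k+\kappa_x)$, and write $\psi'(k)=\psi(k+1)-\psi(k)$. Let $\Prob^-$ and $\E^-$ refer to the law \eqref{eq:law} with sum $\ell-1$. Throughout, $\{x,y,z\}=\Delta$.

\smallskip\noindent\textbf{Step 1.} We make the coupling of \cite[Lemma 5.2]{FQW} explicit. Let $\pi_r$ be the law of $(X_y,X_z)$ given that $X_y+X_z=r$. For $r\ge1$ put $R_y=r+\kappa_y$, $R_z=r+\kappa_z$, $S=R_y+R_z$ and $M=r+\kappa_y+\kappa_z$. Starting from $\pi_{r-1}$, add $1$ to $X_y$ or to $X_z$ with respective probabilities
\[
p_y=\frac{R_zM+SX_z}{S(S-1)},\qquad p_z=\frac{R_yM+SX_y}{S(S-1)} .
\]
They sum to $1$, and $p_y\asymp R_z/S$. We claim that the result has law $\pi_r$. Indeed, lowering $X_y$ by one multiplies the weight \eqref{eq:law} by $c_y(X_y)$, and for $X_y+X_z=r$ the expression
\[
c_y(X_y)(R_zM+SX_z)+c_z(X_z)(R_yM+SX_y)=rR_yR_zM
\]
does not depend on $X$.

Let $\lambda_r$ be the mean of $c_y(X_y)$ under $\pi_r$. It is the ratio of two consecutive normalizing constants, so it is also the mean of $c_z(X_z)$; and $\lambda_0=0$. If $\kappa_y\le\kappa_z$, then $p_y\asymp1$ and $X_y$ has mean at least $(r-1)/2$ under $\pi_{r-1}$. Therefore
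\begin{equation}\label{eq:lambda}
\lambda_r-\lambda_{r-1}=\E_{\pi_{r-1}}[p_y(2X_y+1+\kappa_y)]\asymp r+\min(\kappa_y,\kappa_z).
\end{equation}
For a vector $X$ with sum $\ell-1$, let $p_{xy}$ be the probability $p_y$ above, with $r=r_x=\ell-X_x$. The coupling shows that for $0\le k<\ell$
\begin{equation}\label{eq:deriv}
\big(E_x\psi(X_y)\big)'(k)=-\E^-[p_{xy}\,\psi'(X_y)\mid X_x=k].
\end{equation}

\smallskip\noindent\textbf{Step 2.} We find weights which are preserved by \eqref{eq:deriv}. Define
\[
\nu_x(k)=\Cov(\one_{X_x>k},X_x)/\Prob^-(X_x=k),
\]
and abbreviate $\nu_x(X_x)$ by $\nu_x$. Then $\Cov(\psi(X_x),X_x)=\E^-[\nu_x\psi'(X_x)]$ for every $\psi$. Since $X_x=\ell-X_y-X_z$, formula \eqref{eq:deriv} shows that this also equals $\sum_{y\ne x}\E^-[\nu_yp_{yx}\psi'(X_x)]$. Put $\omega_{xy}=\nu_xp_{xy}+\nu_yp_{yx}$. As $\psi'$ is arbitrary and $p_{xy}+p_{xz}=1$, every function $\phi$ satisfies
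\begin{equation}\label{eq:balance}
2\E^-[\nu_x\phi(X_x)]=\sum_{y\ne x}\E^-[\omega_{xy}\phi(X_x)].
\end{equation}

To estimate $\nu_x$, let $\sigma(k)=c_x(k)-\lambda_{\ell-k}$. Shifting one coordinate in \eqref{eq:law} gives
\[
\E[\sigma(X_x)\psi(X_x)]=\E[(c_x(X_x)-c_y(X_y))\psi(X_x)]=\Lambda\,\E^-\psi'(X_x),
\]
where $\Lambda>0$ does not depend on $x$. Thus $\Cov(\one_{X_x>k},\sigma(X_x))=\Lambda\Prob^-(X_x=k)$. By \eqref{eq:lambda} we have $\sigma'(k)\asymp\ell+\kappa_x+\min(\kappa_y,\kappa_z)$ for all $k$. Increasing functions of $X_x$ are non-negatively correlated, hence $\nu_x\asymp\Lambda/(\ell+\kappa_x+\min(\kappa_y,\kappa_z))$.

The product $(\ell+\kappa_x+\min(\kappa_y,\kappa_z))(\ell+\kappa_y+\kappa_z)$ has the same order for all three choices of $x$. So after rescaling all the weights by one constant we have $\nu_x\asymp\ell+\kappa_y+\kappa_z$. Together with $p_{xy}\asymp(r_x+\kappa_z)/(r_x+\kappa_y+\kappa_z)$ and $r_x\le\ell$, this gives $r_x+\kappa_z\lesssim\nu_xp_{xy}\lesssim\ell+\kappa_z$. Since $r_x+r_y\ge\ell$, at \emph{every} vector $X$ we have
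\begin{equation}\label{eq:omega}
\omega_{xy}\asymp\ell+\kappa_z .
\end{equation}

\smallskip\noindent\textbf{Step 3.} Let $\gamma$ be a small constant multiple of the minimum in the lemma. By \eqref{eq:omega} we can ensure that
\begin{equation}\label{eq:gamma}
\gamma\,\omega_{uv}\le(1-\gamma)\min(\omega_{uw},\omega_{vw}).
\end{equation}
The inequality $B(g)\ge\gamma\|h_wg\|^2$ says that $E_u+E_v+(1-\gamma)E_w$ has no eigenvalue above $2-\gamma$ on centred functions of the counts. Suppose that $f$ is an eigenfunction with such an eigenvalue. Put $g_u=E_uf$, $g_v=E_vf$ and $g_w=(1-\gamma)E_wf$. Then $\mu_xg_x=E_x(g_y+g_z)$, where $\mu_u=\mu_v>1-\gamma$ and $\mu_w>1/(1-\gamma)$.

Put $\phi_x=g_x'(X_x)$; these functions are not all zero. Take differences using \eqref{eq:deriv}, multiply by $2\nu_x\phi_x$, apply $\E^-$ and sum over $x$. By \eqref{eq:balance} we obtain
\[
\E^-\sum_{\{x,y\}}\omega_{xy}\big(\mu_x\phi_x^2+\mu_y\phi_y^2+2\phi_x\phi_y\big)=0 .
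\]
Replacing each $\mu_x$ by its lower bound makes this expectation negative. With $\zeta=\phi_w/(1-\gamma)$, the new integrand is
\[
(1-\gamma)\big[\omega_{uw}(\phi_u+\zeta)^2+\omega_{vw}(\phi_v+\zeta)^2\big]+\omega_{uv}\big[(1-\tfrac\gamma2)(\phi_u+\phi_v)^2-\tfrac\gamma2(\phi_u-\phi_v)^2\big].
\]
It is non-negative by \eqref{eq:gamma}, since $(\phi_u+\zeta)^2+(\phi_v+\zeta)^2\ge\frac12(\phi_u-\phi_v)^2$. This is a contradiction.
\end{proof}

\subsection{The weighted Poincaré inequality}

\begin{proof}[Proof of Theorem \ref{tm:three}]
Lemmas \ref{lm:pos} and \ref{lm:count} give $B\ge0$. Write $\gamma=\gamma_{uv,w}$, $i=a_u+a_v$ and $k=b_u+b_v$, so $s=i+k$. Exchanging $I$ with $J$ and $u$ with $v$ preserves the form of the problem and the value of $\gamma$. We use this symmetry freely.

\smallskip\noindent\textbf{The states with $t=1$.} By symmetry it is enough to consider the event $\mathcal A=\{a_v=1,\ b_u=0\}$. It determines all the counts.

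If $A_Ig=0$ and $g\neq0$, then $|I|\ge2$, so $\gamma\le3\alpha_w$ on $\mathcal A$ and the first bound of Lemma \ref{lm:pos} applies. If $A_Jg=0$, we use the third bound: on $\mathcal A$ the colouring is determined by the class of $w$ and the colouring of $I$, so $h_wg=E_w^Jg-E_wg$ there.

Now let $g$ depend only on the counts. On a $uv$-fibre with $t=1$ the event $\mathcal A$ has probability $i/s$, and $g$ is constant on $\mathcal A$ and on its complement. Hence $\E[(h_wg)^2;\mathcal A]\le(k/s)\|h_wg\|^2$, and we may assume $k\ge1$. Then $\kappa_u=i-1$, $\kappa_v=k-1$, $\ell\ge1$ and $\ell+\kappa_w=\max(a_w,b_w)+1$. Since $\gamma k/s\le\min\{1,\min(i,k)/(a_w+b_w+1)\}$, Lemma \ref{lm:count} finishes this part.

\smallskip\noindent\textbf{The states with $t\ge2$.} From now on $\gamma$ is restricted to these states, and $\delta_u\ge\delta_w\ge\delta_v$. By \eqref{eq:t} we have $t\le\ell+\min(\kappa_u,\kappa_v)$, and clearly $s\ge\max(\kappa_u,\kappa_v)\ge\kappa_w$. So Lemma \ref{lm:count} settles the functions of the counts. By symmetry we may now assume $A_Ig=0$ and $|I|\ge2$.

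Where $a_w\ge1$ we have $\gamma\le4\alpha_w$, and Lemma \ref{lm:pos} applies. Where $a_w=0$ we have $E_wg=0$, and $g=0$ unless $a_u,a_v\ge1$. So it remains to bound $\E[\gamma g^2;\mathcal Z]$, where
\[
\mathcal Z=\{a_w=0,\ a_u\ge1,\ a_v\ge1,\ \gamma>0\}.
\]
On $\mathcal Z$ we have $\gamma\le1/|I|$, and $\delta_w\ge\delta_v$ gives $b_w+1\le b_v\le s$. Lowering $a_x,b_x$ by one and raising $a_w,b_w$ by one multiplies the probability of such a count vector by $\varrho_x=a_xb_x/(b_w+1)$. Thus
\begin{equation}\label{eq:ratio}
\varrho_v\ge1,\qquad\text{and}\qquad\varrho_u\ge\frac{(|I|-1)(t-1)}s\ge\frac{|I|\gamma}4\quad\text{if }a_v=1 .
\end{equation}

\noindent\textbf{Case 1.} $|I|\ge3$. Let $\mathcal F$ be the event that all three colours occur in $I$. By Lemma \ref{lm:pos}, both $\E[g^2;\mathcal F]$ and $\E[(h_xg)^2;a_x\ge1]$ are at most $|I|B(g)$. In any probability space, if $\Prob(\mathcal U)\le K\Prob(\mathcal U')$ with $K\ge1$, then comparing $g$ with its mean gives
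\[
\E[g^2;\mathcal U]\lesssim K\big(\Var g+\E[g^2;\mathcal U']\big).
\]
Take $\mathcal U=\{a_w=0\}$, $\mathcal U'=\{a_w=1\}$ and $K=4/(|I|\gamma)$. For the part of $\mathcal Z$ with $a_v\ge2$, condition on the class of $u$. For the part with $a_v=1$, condition on the class of $v$. In both cases $\gamma$ is constant on $\mathcal U$, we have $\mathcal U'\subset\mathcal F$, and \eqref{eq:ratio} justifies the value of $K$. Averaging over the condition gives $\E[\gamma g^2;\mathcal Z]\lesssim B(g)$.

\noindent\textbf{Case 2.} $|I|=2$ and $A_Jg=g$. Let $g_{xy}=-g_{yx}$ be the value of $g$ when the first element of $I$ has colour $x$ and the second has colour $y$. Let $q_{xy}$ be the probability of this. When exactly the first element has colour $x$, the function $E_xg$ has a constant value $F_x$. Lemma \ref{lm:pos} gives $B(g)\ge\sum_{x\ne y}q_{xy}(g_{xy}-F_x)^2$. If $\mathcal Z\neq\emptyset$, then all these $q_{xy}$ are $\gtrsim\gamma q_{uv}$ by \eqref{eq:ratio}. The quadratic form $\sum_{x\ne y}(g_{xy}-F_x)^2$ in six variables is positive definite, because its vanishing forces $F_x=-F_y$ for all three pairs. So $B(g)\gtrsim\gamma q_{uv}g_{uv}^2$, as required.

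\noindent\textbf{Case 3.} $|I|=2$ and $A_Jg=0$. If $|J|\ge3$, we are in Case 1 by symmetry. If $|J|=2$, Lemma \ref{lm:pos} covers the states with $a_w\ge1$ or $b_w\ge1$. In the other states $g$ vanishes unless $w$ is exceptional, and then $\gamma=0$.
\end{proof}

\begin{corollary}\label{cor:weighted}
Put $\Gamma_e=1+\sum_{w\notin e}\gamma_{e,w}$. If each $z_e$ is constant on the $e$-fibres, then every function $f$ on $\G(D)$ satisfies
\[
\Var f\lesssim\sum_e\E\big[(f-z_e)^2/\Gamma_e\big].
\]
\end{corollary}
\begin{proof}
As $B\ge0$, the eigenvalues $\lambda$ of $H_\Delta$ on the centred functions of a cell are at least $1$, and $\lambda^2-\lambda\ge\lambda-1$. So $\langle g,(H_\Delta^2-H_\Delta)g\rangle\ge B(g)$ on each cell. Combine \eqref{eq:square}, Proposition \ref{pr:disjoint}, Theorem \ref{tm:three} and Lemma \ref{lm:dual}.
\end{proof}

We record three properties of the weights. First, $1\le\Gamma_e\le n$. Second, $\Gamma_e$ is constant on every $e$-fibre with $t_e\ge2$ and $s_e\ge5$. Third, if $t_{uv}=2$ and $s_{uv}=4$, then $d_u=d_v$, and
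\begin{equation}\label{eq:four}
\gamma_{uv,w}\ge1/4\quad\text{for every non-exceptional $w$ of this degree,}
\end{equation}
while an exceptional $w$ has $s_{uw}=s_{vw}=2$.

\section{The structure of a typical realization}\label{sec:typical}

In this section we partition the vertices into classes, and estimate the weights $\Gamma_e$ in terms of these classes.

Fix an integer $L\ge\log_2n$. Call a quantity \textbf{negligible} if it is at most $(nL)^{O(1)}2^{-L}$, and call an event negligible if its probability is. The first lemma uses the decomposition of a symmetric difference into alternating trails, known from canonical path arguments \cite{JS,KTV}.

\begin{lemma}\label{lm:two}
Let $U$ consist of one or two vertices. Let $\varphi=\sum_{j\notin U}\varphi_j$, where $\varphi_j\in\{0,1\}$ is determined by $N(j)\cap U$, and let $\theta$ be a median of $\varphi$. Then $\varphi+L\asymp\theta+L$ outside a negligible event.
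\end{lemma}
\begin{proof}
It suffices to show that $\varphi(G)+L\asymp\varphi(G')+L$ outside a negligible event, for independent uniform $G$ and $G'$. Colour $G\setminus G'$ red and $G'\setminus G$ blue. At every vertex outside $U$, match the red edges with the blue edges uniformly at random. This splits $G\triangle G'$ into closed trails avoiding $U$ and trails with both ends in $U$. Condition on $G\cap G'$, on the uncoloured graph $G\triangle G'$ and on the matchings. Every possible colouring admits the same number of matchings. So the colouring is now given by a fair coin for each trail, conditioned on the event $\mathcal B$ that the red and blue degrees agree on $U$.

We claim that $\Prob(\mathcal B)\gtrsim n^{-2}$ for independent coins. A trail contributes $0$ or $\pm\xi$ to the vector of red minus blue degrees on $U$, where $\xi$ is one of $(2,0)$, $(0,2)$, $(1,1)$, $(1,-1)$. If $k_\xi$ is the sum of the signs of the trails of type $\xi$, then $\mathcal B$ says that $\sum k_\xi\xi=0$. Some attainable $k$ solves this equation. Among the integer solutions with the same parities and in the same closed orthant, choose one whose absolute values are coordinatewise minimal and at most those of $k$. It is attainable as well. By Dickson's lemma there are only finitely many such minimal solutions in all, so its entries are $O(1)$. A sum of at most $n$ random signs takes a given attainable value of size $O(1)$ with probability $\gtrsim n^{-1/2}$. This proves the claim.

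Each $\varphi_j(G)$ depends on at most two coins, and each coin influences at most two of them. So, for independent coins, $\varphi(G)$ splits into three sums of independent indicators. By the Chernoff bound $\varphi(G)+L\asymp\E\varphi(G)+L$, except with probability $O(2^{-L})$. The same holds for $\varphi(G')$ with the same mean, since reversing all coins exchanges $G$ and $G'$. Conditioning on $\mathcal B$ costs a factor $O(n^2)$.
\end{proof}

\begin{definition}
A realization is \textbf{typical} if the following hold, with suitable absolute constants.
\begin{enumerate}[(T1)]
\item The conclusion of Lemma \ref{lm:two} holds for every $t_e$, and for $|A\cap N(j)|$ and $|A\setminus N[j]|$ whenever $j$ is a vertex and $A$ is an interval of vertices.
\item For every triple and any two of its vertices with $d_x\ge d_y$ and $s_{xy}>0$, writing $q=t_{xy}/s_{xy}$,
\[
a_y\lesssim a_x+L,\quad b_x\lesssim b_y+L,\quad q(a_x+a_y)\lesssim a_y+L,\quad q(b_x+b_y)\lesssim b_x+L .
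\]
\end{enumerate}
\end{definition}

The atypical realizations form a negligible event. For (T2), observe that on an $xy$-fibre the counts $a_y$ and $a_x$ are hypergeometric with means $q(a_x+a_y)$ and $(1-q)(a_x+a_y)$, where $q\le1/2$. The same is true of $b_x$ and $b_y$ with their own sum, and hypergeometric variables obey the Chernoff bound \cite{Hoe}. By (T2) and \eqref{eq:t}, a typical realization satisfies
\begin{equation}\label{eq:mono}
t_{uv}\lesssim\min(t_{uw},t_{wv})+L\qquad(u<w<v).
\end{equation}

Now fix a \textbf{reference realization} $G^*$, and mark its parameters with a star. Call a pair $x<y$ \emph{steep} if $d_x-d_y\ge C_1(t^*_{xy}+L)$. Cut $1,\dots,n$ greedily, from the left, into maximal intervals containing no steep pair. These are the \textbf{layers}. If the degrees in a layer differ by at most $C_2L$, cut it further into maximal intervals of constant degree. The resulting intervals, together with the uncut layers, are the \textbf{classes}. Here $C_1$ is a large absolute constant, and $C_2$ is large in terms of $C_1$.

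We consider pairs of classes $(A,B)$ in which $A$ equals or precedes $B$. Such a pair is \textbf{near} if the indices of their layers differ by less than $4L$. Each class belongs to $O(L^2)$ near pairs. Choose powers of two $\tau_{AB}$ and $\rho_{AB}(j)$ with
\[
\tau_{AB}\asymp L+t^*_{\min A,\max B},\qquad 1/\rho_{AB}(j)\asymp L+|A\setminus N^*[j]|+|B\cap N^*(j)| .
\]
(The pair $(A,A)$ is ignored if $|A|=1$.)

\begin{proposition}\label{pr:classes}
Let $G^*$ and $G$ be typical, and let $u<v$ lie in the classes $A$ and $B$. Then the following hold in $G$.
\begin{enumerate}[\rm(a)]
\item If $x,y$ are in the same class, then $s_{xy}\lesssim t_{xy}$ and $d_x\asymp d_y$. In every triple containing both, $a_x+L\asymp a_y+L$ and $b_x+L\asymp b_y+L$.
\item $t_{uv}+L\asymp\tau_{AB}$.
\item If $t_{uv}\ge2$ and $s_{uv}\ge5$, then $\Gamma_{uv}\gtrsim(v-u)t_{uv}/(Ls_{uv})$.
\item If $j$ is the only token of $uv$, then $L\Gamma_{uv}\gtrsim L+|A\setminus N[j]|+|B\cap N(j)|\asymp1/\rho_{AB}(j)$.
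\end{enumerate}
\end{proposition}
\begin{proof}
(a) If $d_x=d_y$, then $s_{xy}=2t_{xy}$. Otherwise the class is a layer $[p,p']$ with $d_p-d_{p'}>C_2L$. The pair $pp'$ is not steep, so (T1) and \eqref{eq:mono} give $d_p-d_{p'}\lesssim C_1(t_{xy}+L)$. As $C_2$ is large, the term $L$ can be absorbed, and $s_{xy}\lesssim t_{xy}$ follows. Now $|d_x-d_y|\lesssim t_{xy}\le\min(d_x,d_y)$, and the last assertion follows from (T2).

(b) By (a) and \eqref{eq:t}, replacing $u$ by $\min A$, and then $v$ by $\max B$, changes $t_{uv}+L$ by a bounded factor. Then use (T1).

(c) Let $u<w<v$ and $q=t_{uv}/s_{uv}$. By (T2), $q(a_u+a_v)\lesssim a_v+L\lesssim L(a_w+1)$, and similarly $q(b_u+b_v)\lesssim L(b_w+1)$. So $\gamma_{uv,w}\gtrsim q/L$.

(d) Let $w\in A\setminus N[j]$ with $w\ne u$. In the triple $\{u,v,w\}$ the vertex $j$ belongs to $I$ and has colour $v$, so $a_v=1$ and $b_u=0$. By (a) we have $a_w+b_w\lesssim a_u+L$ and $a_w=a_w+b_u\ge t_{uw}\gtrsim s_{uw}\ge a_u$. Hence $\gamma_{uv,w}\gtrsim1/L$. The vertices $w\in B\cap N(j)$ with $w\ne v$ are symmetric. The last comparison is (T1).
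\end{proof}

There may be about $n$ classes, as in a half-graph. The next lemma allows us to ignore most pairs of them. As in \cite{EMS}, $D+1^{+x}_{-y}$ is obtained from $D$ by raising $d_x$ and lowering $d_y$ by one.

\begin{lemma}\label{lm:far}
Let $G^*$ be typical. If the classes of $u<v$ are not near, then $\Prob(t_{uv}\ge1)$ is negligible.
\end{lemma}
\begin{proof}
For any two consecutive layers there is a steep pair with one vertex in each. Taking every fourth of these pairs, we find steep pairs $x_iy_i$ with $u<x_1<y_1<\dots<x_L<y_L<v$. We also have $d_{y_i}>d_{x_{i+1}}$, since another steep pair lies between them. Put $D'=D+\sum_i1^{+x_i}_{-y_i}$.

Moving a unit from a larger to a strictly smaller degree does not decrease the number of realizations. This is well known (see \cite{Ber}), and follows from $\binom st\le\binom s{t+1}$ for $2t<s$, applied in each fibre. Starting from $D+1^{+u}_{-v}$, move a unit from $u$ to $x_1$, from each $y_i$ to $x_{i+1}$, and from $y_L$ to $v$. We arrive at $D'$. Replacing $vj$ by $uj$ for a token $j$ is an at most $n$-to-one map, so
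\[
\Prob(t_{uv}\ge1)\le n\,|\G(D+1^{+u}_{-v})|/|\G(D)|\le n\,|\G(D')|/|\G(D)| .
\]

To count $\G(D')$, start from $G\in\G(D)$. For $i=1,\dots,L$, choose a token $j$ of $x_iy_i$ and replace $y_ij$ by $x_ij$. If $s,t$ are the current parameters of the pair, there are $t$ choices, and each resulting graph has exactly $s-t+1$ predecessors. Give the step the weight $1/(s-t+1)$. Then $|\G(D')|$ is the total weight of all such sequences of steps. The total weight of the choices in one step is $t/(s-t+1)\le1$. Each step alters two adjacencies, so $t\le t_{x_iy_i}(G)+2L$. If $G$ is typical, then by (T1) and steepness $t\le(d_{x_i}-d_{y_i})/2$, provided $C_1$ is large, and so $t/(s-t+1)\le1/2$. Therefore $|\G(D')|/|\G(D)|\le2^{-L}+\Prob(G\text{ is atypical})$.
\end{proof}

Call $G$ \textbf{good} if it is typical and all pairs with a token lie in near pairs of classes. For typical $G^*$, the realizations which are not good form a negligible event.

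\section{Every degree sequence can be sampled at nearly linear cost}\label{sec:alg}

In this section we define the chain, prove that it decorrelates quickly, and bound the cost of simulating it.

\subsection{The chain}

Given $G^*$, we run the following three kinds of moves in continuous time. They serve the three kinds of non-trivial fibres: $t=1$; $t\ge2$ with $s\ge5$; and $t=2$ with $s=4$.
\begin{enumerate}[(M1)]
\item For every near pair $(A,B)$ write $\rho=\rho_{AB}$. Each triple $(j,u,v)$ with $u\in A\setminus N[j]$ and $v\in B\cap N(j)$ rings at rate $\rho(j)$. If $u<v$, draw $l\in N(u)\cup\{j\}$ with probability proportional to $\rho(l)$, repeatedly, until $l$ lies in $S'=(N(u)\setminus N[v])\cup\{j\}$. Move the token $j$ of $uv$ to $l$.
\item Take every near pair $(A,B)$, every $0\le i\le\lceil\log_2n\rceil$, and every window $W=(k2^i,(k+2)2^i]$ with integer $k\ge0$. Let $d_A$ be the largest degree in $A$. Each triple $(j,u,v)$ with $u\in(A\cap W)\setminus N[j]$ and $v\in B\cap W\cap N(j)$ rings at rate $d_A/(2^i\tau_{AB})$. With probability $d_u/d_A$ draw a uniform $l\in N(u)$. If $u<v$ and $l\notin N[v]$, move the token $j$ of $uv$ to $l$.
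\item Take every degree $d$ and every power of two $1\le M\le12n$, once with open and once with closed neighbourhoods. Let $Y$ be the set of vertices of degree $d$ whose neighbourhood is shared by at most $M$ vertices. At rate $|Y|$ draw $u,v\in Y$ independently and uniformly. If $u\neq v$ and $s_{uv}=4$, propose a uniform graph from the $uv$-fibre, and let $Y'$ be the corresponding set in that graph. Reject unless $u,v\in Y'$, and in that case accept with probability $\min(1,|Y|/|Y'|)$.
\end{enumerate}
A single move contributes the transition rate
\[
\frac{\rho(j)\rho(l)}{\rho(S')},\qquad\frac1{2^i\tau_{AB}},\qquad\frac1{6\max(|Y|,|Y'|)},
\]
respectively, where $\rho(S')=\sum_{x\in S'}\rho(x)$. Each of these is the same for the reverse move. So for every $G^*$ the chain is reversible with respect to the uniform distribution. Let $\mathcal E$ be its Dirichlet form.

\begin{lemma}\label{lm:gap}
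There are $K=O(L^2)$ and a negligible $\eta$ such that, if $G^*$ is typical and $|f|\le1$, then $\Var f\le K\mathcal E(f)+\eta$.
\end{lemma}
\begin{proof}
We apply Corollary \ref{cor:weighted}, choosing $z_e\in[-1,1]$ fibre by fibre. Since $\Gamma_e\ge1$, the realizations which are not good contribute a negligible amount. Consider the good realizations in one fibre of $e=uv$, where $u\in A$ and $v\in B$. We compare their contribution with the part of $\mathcal E$ coming from the moves made by this pair inside this fibre. If $t_e=0$, take $z_e=f$. Otherwise $(A,B)$ is near.

\smallskip\noindent\textbf{Case 1.} $t_e=1$. Let $f_j$ be the value of $f$ when the token is $j\in S_e$, and let $z_e$ be the $\rho$-weighted mean of these values. By Proposition \ref{pr:classes}(d), the sum of $(f-z_e)^2/\Gamma_e$ over the good realizations of the fibre is at most $O(L)$ times
\[
\sum_{j\in S_e}\rho(j)(f_j-z_e)^2=\frac12\sum_{j,l\in S_e}\frac{\rho(j)\rho(l)}{\rho(S_e)}(f_j-f_l)^2 .
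\]
These are the rates of (M1).

\noindent\textbf{Case 2.} $t_e\ge2$ and $s_e\ge5$. Take $z_e=P_ef$. The weight $\Gamma_e$ is constant on the fibre. By \eqref{eq:slice} and Proposition \ref{pr:classes}(b),(c), the mean of $(f-z_e)^2/\Gamma_e$ is $\lesssim L^2\,\E|\nabla_ef|^2/((v-u)\tau_{AB})$. For the $i$ with $v-u\le2^i<2(v-u)$, some window contains both $u$ and $v$. So (M2) performs every $e$-switch at rate at least $1/(2(v-u)\tau_{AB})$.

\noindent\textbf{Case 3.} $t_e=2$ and $s_e=4$. Let $z_e=f(G_0)$, where $G_0$ minimizes $\Gamma_e$ on the fibre. It suffices to show that (M3) moves from any other $G$ in the fibre to $G_0$ at rate $\gtrsim1/\Gamma$, where $\Gamma=\Gamma_e(G)$. Use open neighbourhoods if $uv$ is a non-edge and closed ones otherwise, and choose $M$ with $6\Gamma\le M<12\Gamma$. The following argument applies both in $G$ and in $G_0$.

A third vertex sharing the neighbourhood of $u$ or of $v$ is not exceptional. By \eqref{eq:four} there are at most $4\Gamma$ of them, so $u,v\in Y$. Again by \eqref{eq:four}, at most $4\Gamma$ vertices $w$ of degree $d_u$ have $a_w+b_w\ge1$. Suppose that $a_w=b_w=0$ and $w\notin S_e$, and put $Z=N(u)\cap N(v)$. If $uv$ is a non-edge, then $N(w)\setminus S_e=Z$. If it is an edge, then $N[w]\setminus S_e=Z\cup e$. So these vertices have at most $16$ different neighbourhoods. Hence $|Y|\le6+4\Gamma+16M\lesssim\Gamma$.
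\end{proof}

\subsection{The cost of the simulation}

We count operations on words of $O(\log(nL))$ bits, including the generation of random words.

\begin{lemma}\label{lm:cost}
Let $G^*$ be typical and start the chain from a uniform realization. After an initialization in time $(nL)^{O(1)}$, the expected work per unit of time is $O(mL^7)$, up to a negligible term. For arbitrary $G^*$ it is $(nL)^{O(1)}$.
\end{lemma}
\begin{proof}
\emph{The data.} For each vertex $j$ keep a binary tree of partial sums over its adjacency vector. It counts and samples the neighbours or the non-neighbours of $j$ in an interval in time $O(\log n)$. Group the triples of (M1) by $(A,B,j)$ and those of (M2) by $(A,B,i,W,j)$. The total rate of a group is a fixed number times the product of two such counts. Keep these rates in one further tree. For each near pair $(A,B)$ and each $u\in A$, keep a tree with the weights $\rho_{AB}(l)$, $l\in N(u)$. Changing one adjacency affects $O(L^2\log n)$ leaves altogether, so it takes time $O(L^4)$.

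For (M3), represent every open and closed neighbourhood by a complete binary tree over the vertex set. Give each node a name by looking up the pair of names of its children in a balanced dictionary, from which unused names are removed. With this standard device equal sets get equal names, and changing one element renames $O(\log n)$ nodes. For each degree keep the occurring neighbourhoods, with their vertices, in a balanced tree ordered and weighted by multiplicity. Then $|Y|$ and a uniform element of $Y$ are available in time $O(\log n)$, and the rates of (M3) are maintained within the same $O(L^4)$ bound.

After a common scaling all ringing rates are integers of $O(\log(nL))$ bits. In every state the expected work per unit of time is $(nL)^{O(1)}$. So we may disregard the atypical states.

\emph{The number of rings.} In a typical state $\rho_{AB}(j)|A\setminus N[j]|\lesssim1$. Hence the total rate of (M1) is $\lesssim\sum_{(A,B)}\sum_{v\in B}d_v\lesssim mL^2$. In (M2), Proposition \ref{pr:classes}(a),(b) shows that each ordered pair $(u,v)$ occurs with $O(\tau_{AB})$ vertices $j$, and that $d_A\lesssim d_u$. So a fixed $(A,B,i,W)$ has total rate $\lesssim\sum_{u\in A\cap W}d_u$, and (M2) has total rate $O(mL^3)$. In (M3) each vertex $u$ is drawn at rate $O(\log n)$, and a ring costs $O(d_uL+L^4)$.

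\emph{The failed draws in} (M1). Put $Z_{uv}=N(u)\cap N[v]$, which is constant on $uv$-fibres. A ring of $(j,u,v)$ causes $\rho(Z_{uv})/\rho(S')$ failed draws on average. Sum $\rho(j)/\rho(S')$ over all graphs of a fibre and all their tokens $j$. For each choice of the other $t-1$ tokens, $j$ runs through $S'$, so the sum is $\binom s{t-1}\le\binom st$. Thus the pair $uv$ causes at most $\E\rho(Z_{uv})$ failed draws per unit of time. In a typical state
\[
\sum_{u\in A,\,v\in B}\rho(Z_{uv})\le\sum_{u\in A}\sum_{l\in N(u)}\rho(l)\big(|B\cap N(l)|+1\big)\lesssim\sum_{u\in A}d_u .
\]
So there are $O(mL^2)$ failed draws per unit of time.
\end{proof}

\begin{theorem}\label{tm:main}
For every graphic $D$ and $0<\varepsilon<1/2$, after a preprocessing in expected time polynomial in $n$ and $\log(1/\varepsilon)$, one can generate exactly uniform realizations $G_1,G_2,\dots$ in expected time $O(m\log^{10}(n/\varepsilon))$ each, with the following property. If $f$ takes at most $R$ values, then $(f(G_1),\dots,f(G_k))$ is within total variation distance $kR\varepsilon$ of $k$ independent copies of $f(G_1)$.
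\end{theorem}
\begin{proof}
Take $L=\lceil C\log(n/\varepsilon)\rceil$ with a large constant $C$. By \cite{OAI}, an exactly uniform element of $\G(D)$ can be generated in expected time polynomial in $n$. Generate two independent ones, $G^*$ and $G_0$. Build the chain from $G^*$ and start it at $G_0$.

Round the number $K$ of Lemma \ref{lm:gap} up to a power of two, and add an independent clock of rate $1/K$. Output the current graph at every $L$th ring of this clock. Only the order of the rings has to be simulated. The chain is stationary, so every output is uniform. The expected time between two outputs is $KL=O(L^3)$, and by Lemma \ref{lm:cost} the expected work is $O(mL^{10})$.

Suppose that $G^*$ is typical. Let $T$ be the transition operator between two rings of the new clock. It is the resolvent of the chain, so
\[
\Var Tg+K\mathcal E(Tg)=\Cov(g,Tg)\le\tfrac12(\Var g+\Var Tg).
\]
If $|g|\le1$, then $|Tg|\le1$, and Lemma \ref{lm:gap} gives $\Var Tg\le\frac13\Var g+\eta$. Thus $\Var T^Lg\le3^{-L}+2\eta\le\varepsilon^2$.

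Apply this to the $R$ indicators $\one_{f=r}$. It follows that the conditional law of $f(G_i)$, given all earlier outputs, has expected total variation distance at most $R\varepsilon/2$ from the law of $f(G_1)$. Replacing the $k$ values by independent copies one at a time, beginning with the last, costs at most $kR\varepsilon/2$. Finally, $G^*$ is atypical with probability at most $\varepsilon/2$.
\end{proof}

\section{A bounded differences inequality for all degree sequences}

The weights are small not only in total, but also at each pair of vertices. This gives the following result.

\begin{theorem}\label{tm:ES}
If $|f(G)-f(G')|\le\sum_{xy\in G\triangle G'}c_{xy}$ for all $G,G'\in\G(D)$, where $c_{xy}\ge0$, then $\Var f\lesssim\log^3n\sum_{xy}c_{xy}^2$. In particular, the covariance matrix of the edge indicators has operator norm $O(\log^3n)$.
\end{theorem}
\begin{proof}
Take $L=\lceil C\log n\rceil$ with $C$ large, fix a typical $G^*$, and apply Corollary \ref{cor:weighted}. For $e=uv$ put $C_j=c_{uj}+c_{vj}$. All choices below satisfy $|f-z_e|\le\sum_jC_j$, so the realizations which are not good contribute $O(\sum c_{xy}^2)$.

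If $t_e=1$, the intervals $[f_j-C_j,f_j+C_j]$, $j\in S_e$, intersect pairwise. Let $z_e$ be a common point. Then $(f-z_e)^2\le2c_{uj}^2+2c_{vj}^2$, where $j$ is the token. Fix $j$ and one of $u,v$. By Proposition \ref{pr:classes}(d), the sum of $1/\Gamma_e$ over the other vertex is $O(L)$ within each class, and so $O(L^3)$ in all.

In the other cases take $z_e=P_ef$. If $t_e\ge2$ and $s_e\ge5$, then by \eqref{eq:slice} the variance on the fibre is at most $2(t_e/s_e)\sum_jC_j^2$. By Proposition \ref{pr:classes}(c) these fibres contribute
\[
\lesssim\sum_{u<v}\frac L{v-u}\sum_j(c_{uj}^2+c_{vj}^2)\lesssim L^2\sum_{xy}c_{xy}^2 .
\]
If $t_e=2$ and $s_e=4$, then $(f-z_e)^2\le4\sum_jC_j^2$. For a vertex $x$, let $V_x$ be the set of all $y$ with $t_{xy}=2$ and $s_{xy}=4$. For $y\in V_x$, no other element of $V_x$ is exceptional for $xy$. So $\sum_{y\in V_x}1/\Gamma_{xy}\le4$ by \eqref{eq:four}, and these fibres contribute $O(\sum c_{xy}^2)$.
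\end{proof}

\section{Sampling without preprocessing}\label{sec:conj}

All our estimates concern variances, and they are used at stationarity. This is why Theorem \ref{tm:main} needs a uniform starting point, and why it controls statistics instead of whole graphs. We have not proved an entropy version of Corollary \ref{cor:weighted}, but we expect that both limitations can be removed.

\begin{conjecture}
For every graphic degree sequence, a realization within total variation distance $\varepsilon$ of uniform can be generated from $D$ alone in time $m\log^{O(1)}(n/\varepsilon)$.
\end{conjecture}

\section*{Appendix: the contribution of disjoint pairs}

We prove Proposition \ref{pr:disjoint}. The plan, which is to pay for the negative terms with the switches between the two pairs, comes from \cite{OAI}. We keep track of what is left over.

Fix disjoint pairs $e=uv$ and $e'=xy$, and call the set of edges between them the \emph{cross}. Let $\mathcal M$ be the event that the cross is a perfect matching. Let $\tau$ exchange the two matchings on $\mathcal M$ and fix all other graphs, and put $Q=Q_{e,e'}=(\id-\tau)/2$. Let $A_e$ be the averaging over the graphs of the $e$-fibre which have the same cross, and define $A_{e'}$ likewise. Put $R_{e,e'}=\one_{\mathcal M}(\id-Q)A_e$. On an $e$-fibre with $x,y\in S_e$, this is the orthogonal projection onto the span of $\one_{\mathcal M}$. On the other $e$-fibres it is zero.

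\medskip\noindent\textbf{Claim.} $\langle h_eg,h_{e'}g\rangle\ge\|Qg\|^2-\frac12\|R_{e,e'}h_eg\|^2-\frac12\|R_{e',e}h_{e'}g\|^2$.

\begin{proof}[Proof of the claim]
The projections $Q$, $A_e$, $A_{e'}$ commute with each other and with $P_e$, $P_{e'}$. For instance, $A_e$ and $P_{e'}$ resample disjoint sets of adjacencies, and $P_{e'}$ preserves the numbers of cross edges at $u$ and at $v$. So the left-hand side splits over the joint eigenspaces. On the range of $Q$ both $h_e$ and $h_{e'}$ are the identity, which gives the term $\|Qg\|^2$. On the kernel of $A_e$ the operator $h_e$ is the identity, so the contribution is non-negative. The same holds for $A_{e'}$. It remains to consider $g_0=(\id-Q)A_eA_{e'}g$.

Fix the graph outside $e\cup e'$, the adjacencies $uv$ and $xy$, and the numbers of neighbours of each outside vertex in $e$ and in $e'$. This fixes the size of the cross, and $g_0$ becomes a function of the cross. If the cross has $r$ edges at $u$ and $c$ edges at $x$, then the number of its completions has the form $F(r)F'(c)$. If its size is not $2$, then $r$ and $c$ are independent and determine it. In that case $P_e$ and $P_{e'}$ commute on such functions, and the contribution is non-negative. If its size is $2$, then $h_eg_0=0$ where $c\ne1$, and $h_{e'}g_0=0$ where $r\ne1$. So the product is supported on $\mathcal M$. Altogether
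\[
\langle h_eg_0,h_{e'}g_0\rangle\ge-\tfrac12\|\one_{\mathcal M}h_eg_0\|^2-\tfrac12\|\one_{\mathcal M}h_{e'}g_0\|^2 .
\]
Finally, $\one_{\mathcal M}h_eg_0=A_{e'}R_{e,e'}h_eg$, and symmetrically for $e'$.
\end{proof}

By the Claim and $Q_{e,e'}h_e=Q_{e,e'}$, the last sum in \eqref{eq:square} is at least
\[
\sum_e\Big\langle h_eg,\sum_{e'}(Q_{e,e'}-R_{e,e'})h_eg\Big\rangle .
\]
Consider an $e$-fibre with parameters $1\le t\le s/2$. On level $k$ the operator $\sum_{e'}Q_{e,e'}$ has eigenvalue $k(s-k+1)/2$. The operator $\sum_{e'}R_{e,e'}$ commutes with the permutations of $S_e$, so it acts on level $k$ as a scalar $r_k\ge0$. Its trace is $\binom s2$, and $r_0=t(s-t)$. Moreover $r_k=0$ for $k\ge3$, because $\one_{\mathcal M}$ is a polynomial of degree two in the token indicators. Using the dimensions of the levels, we obtain
\[
\frac s2-r_1\ge\frac{t(s-t)}{s-1}\ge\frac t2,\qquad\text{and}\qquad r_2\le\frac{\binom s2-2(s-2)}{s(s-3)/2}\le1\quad\text{if }t\ge2 .
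\]
On the levels $k\ge2$ the difference of the two eigenvalues is therefore at least $s-2\ge t/2$. Since $h_eg$ has no component on level $0$, Proposition \ref{pr:disjoint} follows. \qed

\end{document}
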